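\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry,enumitem,hyperref}
\setlist[enumerate]{itemsep=0pt,parsep=0pt,label=(\roman*)}

\def\FF{\mathbb{F}}
\def\ZZ{\mathbb{Z}}
\def\QQ{\mathbb{Q}}
\def\Zp{\mathbb{Z}_p}
\def\Qp{\mathbb{Q}_p}
\def\OK{\mathcal{O}_K}
\def\cL{\mathcal{L}}
\def\cG{\mathcal{G}}
\def\fa{\mathfrak{a}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
\def\fu{\mathfrak{u}}
\def\be{\mathbf{e}}
\def\rbar{\overline{r}}
\def\eqdef{\overset{\mathrm{def}}{=}}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\Ind}{Ind}
\DeclareMathOperator{\Gal}{Gal}
\DeclareMathOperator{\val}{val}
\DeclareMathOperator{\ad}{ad}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
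\newtheorem{remark}[theorem]{Remark}

\title{On Serre weights and the Gelfand--Kirillov dimension for $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Let $K$ be a finite extension of $\Qp$ and $\pi$ an admissible smooth mod $p$ representation of $\GL_n(K)$. We prove that a single Serre weight in the invariants of $\pi$ under the first congruence subgroup bounds the Gelfand--Kirillov dimension of $\pi$ from below. A weight of rank $r$, in a sense that we specify, gives the bound $[K:\Qp]\,r(n-r)$, which is optimal. In particular a generic weight gives the bound $[K:\Qp]\lfloor n^2/4\rfloor$. There is an analogue for every split reductive group. We deduce that every nonzero subrepresentation of a generic Hecke eigenspace in the mod $p$ cohomology of a definite unitary group has more than half of the dimension expected for the whole eigenspace. The proof is local and uses no patching.
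\end{abstract}

\tableofcontents

\section{Introduction}

Let $K$ be a finite extension of $\Qp$. A basic invariant of an admissible smooth mod $p$ representation of $\GL_n(K)$ is its Gelfand--Kirillov dimension. For the Hecke eigenspaces in mod $p$ cohomology it is expected to be $[K:\Qp]\,n(n-1)/2$ (see \cite{GN}). For $n=2$, $K$ unramified and generic Galois representations, this is a theorem of \cite{BHHMS}, \cite{HW} and \cite{Wang}.

The two inequalities in that theorem are of different kinds. The upper bound comes from a local criterion on the first layers of the socle filtration. The lower bound comes from patching and concerns the whole eigenspace, so it does not tell us how large a given subrepresentation is. In this article we give a local criterion for a lower bound, for all $n$ and all $K$.

\medskip

Let $k$ be the residue field of $K$, let $K_1\eqdef\ker(\GL_n(\OK)\to\GL_n(k))$, and let $\FF$ be a finite field into which $k$ embeds. A Serre weight, i.e.\ an irreducible representation of $\GL_n(k)$ over $\FF$, has the form $\bigotimes_{\sigma:k\hookrightarrow\FF}L(\lambda_\sigma)$ with $p$-restricted highest weights $\lambda_\sigma\in\ZZ^n$. For an integer $1\leq r\leq n/2$ we put
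\begin{equation*}
    d_r\eqdef[K:\Qp]\,r(n-r).
\end{equation*}
We say that the Serre weight has \textbf{rank $\geq r$} if, for \emph{at least one} embedding $\sigma$, the weight $\lambda=\lambda_\sigma$ satisfies one of the following conditions (see \S\ref{Sec Pre} for the terminology):
\begin{enumerate}[label=(\alph*)]
    \item the Weyl module of $\lambda$ is irreducible, $\lambda_r-\lambda_{n+1-r}\geq4d_r^3$ and $p>4d_r^3$;
    \item $\lambda$ is $4d_r^3$-deep in its alcove.
\end{enumerate}
The Weyl module is irreducible for instance when $\lambda$ is in the lowest alcove, or is the Steinberg weight. Condition (b) is a genericity condition of the usual kind, with a constant independent of $p$. Our main result is as follows.

\begin{theorem}[Theorem \ref{GK Thm GLn}]\label{Intro Thm main}
    Let $\pi$ be an admissible smooth representation of $\GL_n(K)$ over $\FF$. If some Jordan--H\"older factor of $\pi^{K_1}$ has rank $\geq r$, then
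    \begin{equation*}
        \dim_{\GL_n(K)}(\pi)\geq[K:\Qp]\,r(n-r).
    \end{equation*}
    If $p\geq4d_r^3+n$, there is such a $\pi$ for which equality holds.
\end{theorem}

In particular, one sufficiently generic Serre weight forces the dimension to be at least $[K:\Qp]\lfloor n^2/4\rfloor$. We prove the analogous statement for all split reductive groups in Theorem \ref{GK Thm split}. The number $\lfloor n^2/4\rfloor$ is then replaced by $n(n+1)/2$ for $\mathrm{GSp}_{2n}$, by $n(n-1)/2$ for $\mathrm{SO}_{2n}$ and $\mathrm{SO}_{2n+1}$, by $16$ for $E_6$ and by $27$ for $E_7$. Together with the weight elimination theorem of \cite{LLHL}, Theorem \ref{Intro Thm main} has the following global consequence.

\begin{theorem}[Theorem \ref{Global Thm unitary}]\label{Intro Thm global}
    Let $\pi$ be the representation of $\GL_n(K)$ on the mod $p$ automorphic forms of a definite unitary group, localized at an absolutely irreducible Galois representation $\rbar$, in the setting of \S\ref{Sec global}. Assume that $\rbar$ is sufficiently generic at the places above $p$. Then every nonzero subrepresentation $\pi'$ of $\pi$ satisfies
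    \begin{equation*}
        \dim_{\GL_n(K)}(\pi')\geq[K:\Qp]\lfloor n^2/4\rfloor.
    \end{equation*}
\end{theorem}

No Taylor--Wiles hypothesis is needed. The bound is more than half of $[K:\Qp]\,n(n-1)/2$, so it has the expected order of growth in $n$. For $n\geq3$ it falls short of that number. The examples of equality in Theorem \ref{Intro Thm main} satisfy (a), and we do not know the best bound under (b) when $n\geq3$.

\medskip

We now describe the closest earlier work. Timmins \cite{Tim} excluded dimension $1$ when $K\neq\Qp$. For $n=2$, Hu--Morra--Schraen \cite{HMS} showed that the Iwasawa algebra of the unipotent subgroup acts faithfully on infinite-dimensional irreducible representations. Still for $n=2$, Zhao \cite{Zhao} proved that the dimension is $[K:\Qp]$ under a Casimir annihilation condition, for which Sorgdrager \cite{Sor} had obtained the upper bound. In characteristic $0$ one has the Bernstein inequalities of \cite{AW} and \cite{AJ}. A bound valid for all infinite-dimensional representations cannot exceed $[K:\Qp](n-1)$, as one sees by inducing a character from a parabolic subgroup of type $(1,n-1)$. The point of Theorem \ref{Intro Thm main} is therefore the range $r\geq2$. It can be seen as a mod $p$ counterpart of Howe's theory of rank \cite{Howe}, where the size of a unitary representation is measured on an abelian unipotent radical $N$.

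The proof goes as follows. A Serre weight of rank $\geq r$ is not killed by a certain power of a determinant in the group algebra of $N(k)$. We translate it by the powers of an element which contracts $N$. The annihilators of the translates are ideals in the Iwasawa algebra of a lattice in $N(K)$. They are stable under a compact open subgroup of the Levi subgroup, and they do not contain a large Frobenius power of the determinant. The main step, Theorem \ref{Ideal Thm}, shows that such ideals have large colength. To prove it we produce a valuation by the Brian\c{c}on--Skoda theorem, and we separate the points of its orbit by functions with small denominators.

The use of stable ideals in this setting goes back to \cite{HMS}, and Theorem \ref{Ideal Thm} is a quantitative rigidity statement in the spirit of \cite{Chai}. The idea of bounding a dimension by evaluating over a discrete valuation ring is taken from Arsovski's proof of the $p$-adic Kakeya conjecture \cite{Ars}. Our orbit is not a product set, and the determinant may vanish on it to first order. We deal with this by inverting a matrix of truncated logarithms over a ring of Witt vectors.

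\subsection*{Organization of the article}

In \S\ref{Sec Pre}, we recall the Gelfand--Kirillov dimension and prove two lemmas on algebraic representations. In \S\ref{Sec Witt}, we give the estimates on Witt vectors that we need. In \S\ref{Sec Ideal}, we apply them to stable ideals of commutative Iwasawa algebras. In \S\ref{Sec GK}, we prove Theorem \ref{Intro Thm main} and its analogue for split groups. The global results are in \S\ref{Sec global}.

\subsection*{Notation}

The field $K$ has ring of integers $\OK$, uniformizer $\varpi$, ramification index $e$ and residue field $k$ of cardinality $q=p^f$. We put $W\eqdef W(k)\subseteq\OK$. An embedding $\sigma:k\hookrightarrow\FF$ induces maps $W\to W(\FF)$ and $\OK\to\FF$, which we also call $\sigma$.

For a commutative ring $R$, we write $W_b(R)$ for the ring of Witt vectors $x=(x_0,\ldots,x_{b-1})$ of length $b$, and $[a]$ for the Teichm\"uller lift of $a\in R$. For an additive group $Y$, the standard basis of the group algebra $R[Y]$ is denoted by $(\be(y))_{y\in Y}$.

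\section{Preliminaries}\label{Sec Pre}

In this section, we collect what we need on the Gelfand--Kirillov dimension and on algebraic representations. Our reference for the latter is \cite{Jan}.

\medskip

Let $G$ be a split connected reductive group over $\ZZ$, with a split maximal torus $T$ and a system of positive roots. We let $K_1$ (resp.\ $K(p^i)$) be the kernel of $G(\OK)\to G(k)$ (resp.\ $G(\OK)\to G(\OK/p^i)$). For a nonzero admissible smooth representation $\pi$ of $G(K)$ over $\FF$, the \textbf{Gelfand--Kirillov dimension} $\dim_{G(K)}(\pi)$ is an \emph{integer}, and there is a constant $C>0$ such that
\begin{equation}\label{Pre Eq growth}
    C^{-1}p^{i\dim_{G(K)}(\pi)}\leq\dim_\FF\pi^{K(p^i)}\leq Cp^{i\dim_{G(K)}(\pi)}\qquad\text{for all }i\geq1,
\end{equation}
see \cite[Prop.~2.18]{EP} and \cite[\S5.1]{BHHMS}.

For a dominant weight $\lambda$, let $V(\lambda)$ be the \textbf{Weyl module} of $G_\FF$ and $L(\lambda)$ its irreducible quotient. Let $\rho$ be half the sum of the positive roots. We have $V(\lambda)=L(\lambda)$ if $\langle\lambda+\rho,\alpha^\vee\rangle\leq p$ for all positive roots $\alpha$ (\cite[II.5.6]{Jan}). We say that $\lambda$ is \textbf{$\delta$-deep} (in its alcove) if
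\begin{equation*}
    |\langle\lambda+\rho,\alpha^\vee\rangle-pa|>\delta\qquad\text{for all roots $\alpha$ and all $a\in\ZZ$.}
\end{equation*}
If $G$ is not a torus this implies $p>2\delta$. For a family $(\lambda_\sigma)_{\sigma:k\hookrightarrow\FF}$ of dominant weights, $G(k)$ acts on $\bigotimes_\sigma L(\lambda_\sigma)$, through $\sigma$ on the factor of index $\sigma$.

Let $\fu^+$ (resp.\ $\fu^-$) be the sum of the positive (resp.\ negative) root spaces of $\Lie G_\FF$.

\begin{lemma}\label{Pre Lem deep}
    Let $\lambda$ be dominant and $\delta$-deep. Let $u$ be a nonzero element of the enveloping algebra $U(\fu^+)$. Assume that each weight occurring in $u$ has all its coefficients on the simple roots $\leq\delta$. Then $uL(\lambda)\neq0$.
\end{lemma}

\begin{proof}
    Conjugating by the longest element of the Weyl group, we may work with $\fu^-$ instead. Let $\nu$ be a sum of simple roots with all coefficients $\leq\delta$. It suffices to show that applying $U(\fu^-)_{-\nu}$ to a highest weight vector gives an injection $U(\fu^-)_{-\nu}\to L(\lambda)_{\lambda-\nu}$.

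    The exponents of a PBW monomial of weight $-\nu$ are at most $\delta<p$. So no divided powers are needed in this weight, and $U(\fu^-)_{-\nu}\to V(\lambda)_{\lambda-\nu}$ is surjective. For $w\neq1$ in the Weyl group there is a simple root $\alpha$ with $w\cdot\lambda\leq\lambda-\langle\lambda+\rho,\alpha^\vee\rangle\alpha$, hence $\lambda-\nu\not\leq w\cdot\lambda$. Thus only $w=1$ contributes to Kostant's formula for $\dim V(\lambda)_{\lambda-\nu}$, and the surjection is bijective.

    Finally, let $L(\lambda')$ be a composition factor of $V(\lambda)$ with $\lambda'\neq\lambda$. By the strong linkage principle (\cite[II.6.13]{Jan}) we have $\lambda'\leq\lambda-c\alpha$ for a positive root $\alpha$ and a positive integer $c\equiv\langle\lambda+\rho,\alpha^\vee\rangle\bmod p$. As $c>\delta$, the weight $\lambda-\nu$ does not occur in $L(\lambda')$. Hence $V(\lambda)_{\lambda-\nu}\cong L(\lambda)_{\lambda-\nu}$.
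\end{proof}

Now let $G=\GL_n$ and $1\leq r\leq n/2$. The elementary matrices $E_{ij}$ with $i\leq r$ and $j>n-r$ commute, and we put
\begin{equation*}
    \Delta_r\eqdef\det(E_{ij})_{i\leq r,\ j>n-r}\in U(\fu^+).
\end{equation*}

\begin{lemma}\label{Pre Lem Cayley}
    Let $\lambda$ be dominant, and let $c\geq1$ satisfy $c\leq\lambda_r-\lambda_{n+1-r}$ and $c+r-1<p$. Then $\Delta_r^cV(\lambda)\neq0$.
\end{lemma}

\begin{proof}
    Let $v_1,\ldots,v_n$ be the standard basis of $\FF^n$. In the representation
    \begin{equation*}
        {\det}^{\lambda_n}\otimes\bigotimes_{i=1}^{n-1}\big(\textstyle\bigwedge^i\FF^n\big)^{\otimes(\lambda_i-\lambda_{i+1})},
    \end{equation*}
    the highest weight vector generates a quotient of $V(\lambda)$ (\cite[II.2.13]{Jan}). This quotient contains the tensor product $v^-$ of the vectors $v^-_i\eqdef v_{n-i+1}\wedge\cdots\wedge v_n$.

    Let $Z=(Z_{ij})_{i\leq r,\,j>n-r}$ be an $r\times r$ matrix of variables and put $g=1+\sum Z_{ij}E_{ij}$. The coefficient of $v_i^-$ in $gv_i^-$ is $1$. If $r\leq i\leq n-r$, the coefficient of $v_1\wedge\cdots\wedge v_r\wedge v_{n-i+1}\wedge\cdots\wedge v_{n-r}$ in $gv_i^-$ is $\pm\det Z$. There are $\lambda_r-\lambda_{n+1-r}\geq c$ tensor factors with $r\leq i\leq n-r$, so there is a linear form $\phi$ with $\phi(gv^-)=(\det Z)^c$. Cayley's identity (see \cite{CSS}) states that
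    \begin{equation*}
        \det(\partial/\partial Z_{ij})(\det Z)^a=a(a+1)\cdots(a+r-1)(\det Z)^{a-1}.
    \end{equation*}
    Therefore $\phi(\Delta_r^cv^-)=\det(\partial/\partial Z_{ij})^c(\det Z)^c=\prod_{a=1}^ca(a+1)\cdots(a+r-1)$, which is nonzero in $\FF$.
\end{proof}

\section{Witt vectors}\label{Sec Witt}

In this section, we define logarithms with values in Witt vectors and show that they are linear up to a small error.

\medskip

Throughout this section we fix an embedding $\sigma:k\hookrightarrow\FF$, a finite free $W$-module $Y$ and an integer $b\geq1$. Let $(\beta_\nu)_{1\leq\nu\leq f}$ be a $\Zp$-basis of $W$ and $(\beta_\nu^*)$ its dual basis for the trace form. For $\gamma\in W$ and for an embedding $\tau:k\hookrightarrow\FF$, duality gives
\begin{equation}\label{Witt Eq dual}
    \sum_\nu\beta_\nu^*\otimes\gamma\beta_\nu=\sum_\nu\gamma\beta_\nu^*\otimes\beta_\nu\ \text{ in }W\otimes_{\Zp}W,\qquad
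    \sum_\nu\sigma(\beta_\nu^*)\tau(\beta_\nu)=\begin{cases}1&\text{if }\tau=\sigma\\0&\text{if }\tau\neq\sigma.\end{cases}
\end{equation}
Let $\ell(z)\eqdef\sum_{i=1}^{p-1}(-1)^{i-1}(z-1)^i/i\in\ZZ_{(p)}[z]$ be the truncated logarithm. For $y\in Y$ we define
\begin{align*}
    \cL(y)&\eqdef\sum_\nu\sigma(\beta_\nu^*)\,\ell\big([\be(\beta_\nu y)]\big)\in W_b(\FF[Y]),\\
    X(y)&\eqdef\cL(y)_0=\sum_\nu\sigma(\beta_\nu^*)\,\ell\big(\be(\beta_\nu y)\big)\in\FF[Y].
\end{align*}
The element $X(y)$ lies in the augmentation ideal. Its coefficients are in $\sigma(k)$, so that
\begin{equation}\label{Witt Eq Frob}
    X(y)^q=X(qy).
\end{equation}

Let $A$ be a discrete valuation ring containing $\FF$, with maximal ideal $\fm_A$, fraction field $C$ and valuation $\val:C^\times\to\QQ$. For $\varphi=\sum c_y\be(y)\in C[Y]$ we put $\val(\varphi)\eqdef\min_y\val(c_y)$. A \textbf{character} is a group homomorphism $\eta:Y\to1+\fm_A$. It defines ring homomorphisms $C[Y]\to C$ and $W_b(C[Y])\to W_b(C)$, both written $\varphi\mapsto\varphi(\eta)$. We have $\val(\varphi(\eta))\geq\val(\varphi)$ for $\varphi\in C[Y]$.

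For a real number $\kappa>0$ and $x\in W_b(C[Y])$ we put
\begin{equation*}
    w_\kappa(x)\eqdef\min_{0\leq l<b}\big(p^{-l}\val(x_l)+\kappa l\big).
\end{equation*}
These are the usual Gauss valuations of $p$-adic Hodge theory, truncated at length $b$. We include the proof of their basic properties.

\begin{lemma}\label{Witt Lem Gauss}
\begin{enumerate}
    \item We have $w_\kappa(x\pm x')\geq\min(w_\kappa(x),w_\kappa(x'))$ and $w_\kappa(xx')\geq w_\kappa(x)+w_\kappa(x')$.
    \item If $x\in W_b(A[Y])$, then $w_\kappa(x)\geq\min(\val(x_0),\kappa)\geq0$.
    \item Let $\Xi$ be a square matrix over $W_b(A)$ with $\val((\det\Xi)_0)=\kappa$. Then $\Xi$ is invertible over $W_b(C)$, and the entries of $\Xi^{-1}$ satisfy $w_\kappa\geq-\kappa$.
\end{enumerate}
\end{lemma}

\begin{proof}
    The component $(x\pm x')_l$ is an integral polynomial in the $x_i,x_i'$ with $i\leq l$. It is homogeneous of degree $p^l$ when $x_i$ and $x_i'$ are given degree $p^i$. This gives the first inequality of (i). For the second, write $x=\sum_iV^i[x_i]$, where $V$ is the Verschiebung, and use the formula $V^i[a]\cdot V^l[a']=V^{i+l}[a^{p^l}a'^{p^i}]$, which holds in characteristic $p$. Part (ii) is clear.

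    For (iii), put $x=\det\Xi$ and write $x=[x_0](1+\varepsilon)$ with $\varepsilon=[x_0^{-1}]\cdot(0,x_1,\ldots,x_{b-1})$. Then $\varepsilon$ is nilpotent, and $w_\kappa(\varepsilon)\geq0$ by (i) and (ii). The geometric series gives $w_\kappa(x^{-1})\geq-\kappa$, and we conclude by Cramer's rule.
\end{proof}

\begin{lemma}\label{Witt Lem linear}
    Let $0<s\leq\kappa$ and let $\eta$ be a character with $\val(\eta(y)-1)\geq s$ for all $y\in Y$. Let $\fa$ be the ideal of $W_b(A)$ defined by $w_\kappa\geq ps$. Then the map
    \begin{equation*}
        Y\to W_b(A)/\fa,\qquad y\mapsto\cL(y)(\eta)
    \end{equation*}
    is additive, vanishes on $p^bY$, and sends $\gamma y$ to $\sigma(\gamma)\cL(y)(\eta)$ for $\gamma\in W$.
\end{lemma}

\begin{proof}
    By Lemma \ref{Witt Lem Gauss}, $\fa$ is an ideal and $w_\kappa([\eta(y)]-1)\geq s$. The polynomial $\ell(zz')-\ell(z)-\ell(z')$ lies in the ideal $(z-1,z'-1)^p$ of $\ZZ_{(p)}[z,z']$. Hence $y\mapsto\ell([\eta(y)])$ is additive modulo $\fa$. Since $p^b$ kills $W_b(A)$, this map factors through $Y/p^bY$, and so it is $\Zp$-linear. The last assertion now follows from the first identity of (\ref{Witt Eq dual}).
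\end{proof}

\section{Stable ideals of Iwasawa algebras}\label{Sec Ideal}

In this section, we bound from below the colength of an ideal of a commutative Iwasawa algebra which is stable under a large group of automorphisms. The result is Theorem \ref{Ideal Thm}.

\medskip

We keep $\sigma$ and $Y$ as in \S\ref{Sec Witt}. Let $m\geq1$ be the rank of $Y$ over $W$, and put
\begin{equation*}
    d\eqdef mf,\qquad b\eqdef d(f+1).
\end{equation*}
Note that $f$ divides $b$. The Iwasawa algebra $\Lambda\eqdef\FF[\![Y]\!]$ is a regular local ring of dimension $d$. Its maximal ideal $\fm_\Lambda$ is generated by the elements $\be(y)-1$.

We fix $y_1,\ldots,y_m\in Y$ and $B_1,\ldots,B_m\in\End_W(Y)$, and we write $B_\gamma\eqdef\sum_t\gamma_tB_t$ for $\gamma\in W^m$. We also fix a subgroup $H\subseteq\Aut_W(Y)$ with the following property:
\begin{equation}\label{Ideal Eq H}
    \text{for all $i\geq1$ and $\gamma\in W^m$, some $h\in H$ satisfies $h\equiv1+p^iB_\gamma\bmod p^{2i}\End_W(Y)$.}
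\end{equation}
Finally we define
\begin{equation*}
    D\eqdef\det\big(X(B_ty_{t'})\big)_{1\leq t',t\leq m}\in\FF[Y]\subseteq\Lambda.
\end{equation*}

\begin{theorem}\label{Ideal Thm}
    Let $J$ be an $H$-stable ideal of $\Lambda$ and let $j\geq b$ be an integer. Assume that:
    \begin{enumerate}
        \item $\be(p^{j+1}y)-1\in J$ for all $y\in Y$;
        \item $D^{2dbp^j}\notin J$.
    \end{enumerate}
    Then $\dim_\FF\Lambda/J\geq p^{dbc}$, where $c\eqdef\lfloor(j-b)/(b+f+1)\rfloor$. In particular
    \begin{equation*}
        \dim_\FF\Lambda/J\geq p^{-2db}\cdot p^{jd^2/(d+1)}.
    \end{equation*}
\end{theorem}

\begin{proof}
    The second inequality follows from the first, because $c\geq j/(b+f+1)-2$ and $b/(b+f+1)=d/(d+1)$. We prove the first in four steps.

    \paragraph{\textit{Step 1: a valuation.}} We use two facts from commutative algebra. In a regular local ring of dimension $d$, the integral closure of the $d$-th power of an ideal is contained in that ideal (the Brian\c{c}on--Skoda theorem, see \cite[\S13.3]{HS}). In a noetherian domain, an element is integral over an ideal if it lies in the extension of that ideal to every discrete valuation ring of the fraction field containing the domain (\cite[\S6.8]{HS}). By (ii) we obtain a discrete valuation ring $A\supseteq\Lambda$ with
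    \begin{equation*}
        2dbp^j\val(D)<d\val(J).
    \end{equation*}
    In particular $\val(J)>0$. By (i) we have $\val(J)\leq p^{j+1}\val(\fm_\Lambda)$, so we may normalize the valuation by $\val(\fm_\Lambda)=1$. Put $\theta\eqdef\val(D)$. Since $D\in\fm_\Lambda^m$, we get
    \begin{equation}\label{Ideal Eq theta}
        \theta\geq m\geq1,\qquad b\theta<p/2,\qquad\val(J)>p^j.
    \end{equation}
    We use the notation of \S\ref{Sec Witt} for this ring $A$. Let $\xi$ be the character which sends $y$ to the image of $\be(y)$ in $A$.

    \paragraph{\textit{Step 2: reading $b$ digits.}} Let $i\geq0$ be a multiple of $f$ and let $\gamma\in W^m$. We say that a character $\zeta$ has \textbf{type $(i,\gamma)$} if $\zeta=\xi\circ(p^iE)$ for some $E\in\End_W(Y)$ with $E\equiv B_\gamma\bmod p^b$. Put $Q\eqdef mb(q-1)+1$. By (\ref{Ideal Eq theta}) we have $Q\leq p^{f+1}$.

    \medskip\noindent\textit{Claim.} There is $g_{i,\gamma}\in C[Y]$ with $\val(g_{i,\gamma})\geq-(Q-1)p^{i+b}/2$ such that, for every character $\zeta$ of type $(i,\gamma')$,
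    \begin{equation*}
        \begin{cases}
            g_{i,\gamma}(\zeta)\in1+\fm_A&\text{if }\gamma'\equiv\gamma\bmod p^b\\
            \val(g_{i,\gamma}(\zeta))\geq p^{i+b}/2&\text{otherwise.}
        \end{cases}
    \end{equation*}

    To prove the Claim, put $\eta\eqdef\xi\circ p^i$ and $\kappa\eqdef\theta p^i$. We have $\val(\eta(y)-1)\geq p^i$ for all $y$. Consider the matrix
    \begin{equation*}
        \Xi\eqdef\big(\cL(B_ty_{t'})(\eta)\big)_{t',t}\in\mathrm{M}_m(W_b(A)).
    \end{equation*}
    By (\ref{Witt Eq Frob}), $(\det\Xi)_0=D(\eta)=D(\xi)^{p^i}$ has valuation $\kappa$. So Lemma \ref{Witt Lem Gauss}(iii) applies, and we define the column vector
    \begin{equation*}
        u=(u_t)_t\eqdef\Xi^{-1}\big(\cL(y_{t'})\big)_{t'}-\sigma(\gamma)\in W_b(C[Y])^m.
    \end{equation*}
    It satisfies $w_\kappa(u_t)\geq-\kappa$. By (\ref{Ideal Eq theta}), the components $u_{t,l}$ of $u_t$ (for $0\leq l<b$) therefore satisfy
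    \begin{equation}\label{Ideal Eq denom}
        \val(u_{t,l})\geq-p^{l+i}\theta(l+1)>-p^{l+i+1}/2.
    \end{equation}
    Let $\zeta=\eta\circ E$ have type $(i,\gamma')$. As $E$ is $W$-linear, we have $\cL(y_{t'})(\zeta)=\cL(Ey_{t'})(\eta)$. By Lemma \ref{Witt Lem linear} with $s=p^i$, this differs from $\sum_t\Xi_{t',t}\,\sigma(\gamma'_t)$ by an element with $w_\kappa\geq p^{i+1}$. Hence
    \begin{equation*}
        u(\zeta)=\sigma(\gamma'-\gamma)+\varepsilon\qquad\text{with }w_\kappa(\varepsilon_t)\geq p^{i+1}-\kappa\text{ for all }t.
    \end{equation*}
    Using (\ref{Ideal Eq theta}) again, we get
    \begin{equation}\label{Ideal Eq error}
        \val(\varepsilon_{t,l})\geq p^{l+i}\big(p-\theta(l+1)\big)>p^{l+i+1}/2.
    \end{equation}
    In particular $u(\zeta)\in W_b(A)^m$. We now take
    \begin{equation*}
        g_{i,\gamma}\eqdef\prod_{t=1}^m\prod_{l=0}^{b-1}\big(1-u_{t,l}^{q-1}\big)^{p^{b-1-l}}.
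    \end{equation*}
    By (\ref{Ideal Eq denom}), each of the $mb$ factors has valuation at least $-(q-1)p^{i+b}/2$, which gives the bound on $\val(g_{i,\gamma})$.

    If $\gamma'\equiv\gamma\bmod p^b$, then $u(\zeta)=\varepsilon$, and $g_{i,\gamma}(\zeta)\in1+\fm_A$ by (\ref{Ideal Eq error}). Otherwise choose $t$ such that $\sigma(\gamma'_t-\gamma_t)\neq0$ in $W_b(\FF)$. Let $x\in\sigma(k)^\times$ be the first nonzero component of this Witt vector, and let $l$ be its index. Since the earlier components vanish, the addition produces no carry in index $l$, so $u_{t,l}(\zeta)=x+\varepsilon_{t,l}$. As $x^{q-1}=1$, the factor of index $(t,l)$ of $g_{i,\gamma}(\zeta)$ has valuation at least $p^{b-1-l}\val(\varepsilon_{t,l})\geq p^{i+b}/2$. The other factors lie in $A$. This proves the Claim.

    \paragraph{\textit{Step 3: separating the points of the orbit.}} Let $S\subseteq W^m$ be a set of representatives modulo $p^b$, so that $|S|=p^{db}$. For $1\leq a\leq c$ and $\gamma\in S$, we choose by (\ref{Ideal Eq H}) an element $h_a(\gamma)\in H$ with
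    \begin{equation*}
        h_a(\gamma)\equiv1+p^{ab}B_\gamma\bmod p^{(a+1)b}.
    \end{equation*}
    For $\omega=(\omega_1,\ldots,\omega_c)\in S^c$ and $0\leq a\leq c$, put $h_{\omega,a}\eqdef h_1(\omega_1)\cdots h_a(\omega_a)$. Put also $\xi_\omega\eqdef\xi\circ h_{\omega,c}$.

    Suppose that $\omega,\omega'\in S^c$ have the same first $a-1$ entries, where $1\leq a\leq c$. Since $h_{\omega,a-1}\equiv1\bmod p^b$, we have $h_{\omega',c}-h_{\omega,a-1}\equiv p^{ab}B_{\omega'_a}\bmod p^{(a+1)b}$. In other words,
    \begin{equation}\label{Ideal Eq type}
        \xi_{\omega'}\cdot(\xi\circ h_{\omega,a-1})^{-1}\text{ has type }(ab,\omega'_a).
    \end{equation}
    Let $\varphi_{\omega,a}$ be the image of $g_{ab,\omega_a}$ under the $C$-algebra automorphism $\be(y)\mapsto\xi(h_{\omega,a-1}y)^{-1}\be(y)$ of $C[Y]$, which preserves $\val$. We define
    \begin{equation*}
        \varphi_\omega\eqdef\prod_{a=1}^c\varphi_{\omega,a}^{\,(Qp^b)^{c-a}}\in C[Y],\qquad R\eqdef p^{(c+1)b}/2.
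    \end{equation*}
    By the Claim, the factor of index $a$ has valuation at least $-(Q-1)Q^{c-a}R$, and so does its value at any character. Summing over $a$, and using $Q\leq p^{f+1}$ and the definition of $c$, we obtain
    \begin{equation}\label{Ideal Eq phi}
        \val(\varphi_\omega)\geq-(Q^c-1)R\geq-p^{c(b+f+1)+b}\geq-p^j.
    \end{equation}

    By (\ref{Ideal Eq type}) and the Claim, we have $\varphi_\omega(\xi_\omega)\in1+\fm_A$. Now let $\omega'\neq\omega$, and let $a$ be the first index where they differ. In $\varphi_\omega(\xi_{\omega'})$, the factors of index $<a$ are units and the factor of index $a$ has valuation at least $Q^{c-a}R$. Therefore
    \begin{equation*}
        \val\big(\varphi_\omega(\xi_{\omega'})\big)\geq Q^{c-a}R-\sum_{a<a'\leq c}(Q-1)Q^{c-a'}R=R>0.
    \end{equation*}
    Thus the matrix $(\varphi_\omega(\xi_{\omega'}))_{\omega,\omega'}$ has entries in $A$ and is the identity modulo $\fm_A$. In particular it is invertible over $A$.

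    \paragraph{\textit{Step 4: counting.}} Since $J$ is $H$-stable, the composite of $h_{\omega,c}:\Lambda\to\Lambda$ with $\Lambda\to A/JA$ vanishes on $J$. These maps define an $A$-linear map
    \begin{equation*}
        A\otimes_\FF(\Lambda/J)\to(A/JA)^{S^c},
    \end{equation*}
    which sends the image of $\varphi\in A[Y]$ to $(\varphi(\xi_\omega))_\omega$. Choose $z\in A$ with $\val(z)=p^j$. By (\ref{Ideal Eq phi}) we have $z\varphi_\omega\in A[Y]$ for all $\omega$. So by Step 3 the image of the map contains $(zA/JA)^{S^c}$. By (\ref{Ideal Eq theta}) we have $zA/JA\neq0$, so this submodule needs $|S|^c=p^{dbc}$ generators. On the other hand $A$ is a principal ideal domain, so every subquotient of the free module $A\otimes_\FF(\Lambda/J)$ can be generated by $\dim_\FF\Lambda/J$ elements. This completes the proof.
\end{proof}

\section{A lower bound of the Gelfand--Kirillov dimension}\label{Sec GK}

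In this section, we first show that a representation of small dimension satisfies an exact identity, see Theorem \ref{GK Thm identity}. We then test this identity on Serre weights.

\medskip

Let $G$ be as in \S\ref{Sec Pre} and let $\mu$ be a dominant noncentral cocharacter of $T$. Let $M$ be the centralizer of $\mu$, and let $h\geq1$ be the largest value of $\langle\alpha,\mu\rangle$ on the roots $\alpha$. Let $N$ be the product of the root groups with $\langle\alpha,\mu\rangle=h$, let $\fn$ be its Lie algebra over $\OK$, and put
\begin{equation*}
    s=s(\mu)\eqdef\dim N,\qquad d\eqdef[K:\Qp]\,s,\qquad b\eqdef d(f+1).
\end{equation*}
These root groups commute with each other and $M$ normalizes $N$. The root coordinates identify $N(K)$ with $\fn\otimes_{\OK}K$ and $N(\OK)$ with $\fn$. The conjugation action of $M$ on $N$ commutes with that of $\mu$, which is by scalars. It is therefore linear, hence equal to the adjoint action.

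We fix an embedding $\sigma:k\hookrightarrow\FF$, an $\OK$-basis $x_1,\ldots,x_s$ of $\fn$, and elements $C_1,\ldots,C_s$ of the Lie algebra $\Lie M$ over $\OK$. With $X$ as in \S\ref{Sec Witt} and $\fn_\FF\eqdef\fn\otimes_{\OK,\sigma}\FF$, we define
\begin{align*}
    D_0&\eqdef\det\big(X([C_t,x_{t'}])\big)_{t',t}\in\FF[N(\OK)],\\
    P&\eqdef\det\big([C_t,x_{t'}]\otimes1\big)_{t',t}\in\Sym^s(\fn_\FF)\subseteq U(\fu^+).
\end{align*}

\begin{theorem}\label{GK Thm identity}
    Let $\pi$ be a nonzero admissible smooth representation of $G(K)$ over $\FF$. If $\dim_{G(K)}(\pi)<d$, then $D_0^{2dbe}$ annihilates every vector of $\pi$ which is fixed by $N(K)\cap K_1$.
\end{theorem}

\begin{proof}
    We apply \S\ref{Sec Ideal} to the compact subgroup $Y\eqdef\varpi^{1-e}\fn$ of $N(K)$. It has rank $m=es$ over $W$, so $d$ and $b$ have the same meaning as there. Moreover $pY=\varpi\fn=N(K)\cap K_1$. As elements of $Y$ and of $\End_W(Y)$ we take respectively
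    \begin{equation*}
        \varpi^{a'+1-e}x_{t'}\quad\text{and}\quad\varpi^a\ad(C_t),\qquad0\leq a,a'\leq e-1,\quad1\leq t,t'\leq s.
    \end{equation*}
    Let $H$ be the image of $M(\OK)$ in $\Aut_W(Y)$. Each $B_\gamma$ lies in $\ad(\Lie M)$. Since $M$ is smooth, the kernel of $M(\OK/p^{2i})\to M(\OK/p^i)$ is $p^i\Lie M/p^{2i}\Lie M$, and its elements lift to $M(\OK)$. This gives (\ref{Ideal Eq H}).

    The entries of the matrix defining $D$ are the $X(\varpi^{a+a'+1-e}[C_t,x_{t'}])$. Those with $a+a'\geq e$ annihilate the $\FF[Y]$-module $\pi^{pY}$. Modulo these entries the matrix is block triangular, and each of the $e$ blocks with $a+a'=e-1$ has determinant $D_0$. Hence $D$ acts on $\pi^{pY}$ as $\pm D_0^e$.

    Suppose that $D^{2db}$ does not annihilate some vector of $\pi^{pY}$, and let $U$ be the $M(\OK)$-representation generated by this vector. Then $U$ is a finite-dimensional subspace of $\pi^{pY}$, fixed by $K(p^{i_0})$ for some $i_0\geq1$. Let $l\geq b$ be a multiple of $f$, and put
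    \begin{equation*}
        j\eqdef hl,\qquad g\eqdef\mu(p^l)\in T(K),\qquad J\eqdef\{x\in\Lambda:x\cdot gU=0\}.
    \end{equation*}
    As $g$ centralizes $M(\OK)$, the ideal $J$ is $H$-stable. As operators on $\pi$ we have $\be(p^jy)g=g\be(y)$ for $y\in Y$, and hence $D^{p^j}g=gD$ by (\ref{Witt Eq Frob}). So $J$ satisfies both assumptions of Theorem \ref{Ideal Thm}, and
    \begin{equation}\label{GK Eq lower}
        \dim_\FF\Lambda/J\geq p^{-2db}\cdot p^{jd^2/(d+1)}.
    \end{equation}

    On the other hand $|\langle\alpha,\mu\rangle|\leq h$ for all roots $\alpha$, so the Iwahori decomposition gives $g^{-1}K(p^{j+i_0})g\subseteq K(p^{i_0})$. Thus $gU$ is contained in $\pi^{K(p^{j+i_0})}$, which is stable under $N(\OK)$. Evaluation on a basis of $gU$ embeds $\Lambda/J$ into a sum of $\dim_\FF U$ copies of $\Lambda gU$. Therefore
    \begin{equation}\label{GK Eq upper}
        \dim_\FF\Lambda/J\leq\dim_\FF U\cdot[Y:N(\OK)]\cdot\dim_\FF\pi^{K(p^{j+i_0})}.
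    \end{equation}
    We let $l$ tend to infinity and compare (\ref{GK Eq lower}), (\ref{GK Eq upper}) and (\ref{Pre Eq growth}). This gives
    \begin{equation*}
        \dim_{G(K)}(\pi)\geq d^2/(d+1)>d-1.
    \end{equation*}
    Since the dimension is an integer, it is at least $d$, a contradiction.
\end{proof}

\begin{corollary}\label{GK Cor criterion}
    Let $\pi$ be an admissible smooth representation of $G(K)$ over $\FF$. Assume that:
    \begin{enumerate}
        \item the $G(k)$-representation $\pi^{K_1}$ has a subquotient $V\cong\bigotimes_\tau L(\lambda_\tau)$;
        \item we have $P^{2dbe}L(\lambda_\sigma)\neq0$.
    \end{enumerate}
    Then $\dim_{G(K)}(\pi)\geq d$.
\end{corollary}

\begin{proof}
    We grade each $L(\lambda_\tau)$ by the weights of $\mu$, and we give $V$ the total grading. For $y\in\fn$, let $y_\tau$ be the operator on $V$ given by the action of $y\otimes1\in\fn\otimes_{\OK,\tau}\FF$ on the factor $L(\lambda_\tau)$. It has degree $h$.

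    The action of the vector group $N_\FF$ on an algebraic representation is polynomial, and its homogeneous part of degree $i$ raises the weights of $\mu$ by $ih$. Hence, up to operators of degree $>h$, both $\be(y)-1$ and $\ell(\be(y))$ act on $V$ as $\sum_\tau y_\tau$. By the second identity of (\ref{Witt Eq dual}), $X(y)$ acts as $y_\sigma$ up to operators of degree $>h$. It follows that $D_0^{2dbe}$ acts on $V$ as $P^{2dbe}$ on the factor $L(\lambda_\sigma)$, up to operators of higher degree. By (ii) this action is nonzero, and we conclude by (i) and Theorem \ref{GK Thm identity}.
\end{proof}

We note for later use that the degree of $P^{2dbe}$ is
\begin{equation}\label{GK Eq degree}
    2dbes=2d^3(f+1)/f\leq4d^3.
\end{equation}

\begin{theorem}\label{GK Thm GLn}
    Let $1\leq r\leq n/2$ and $d_r=[K:\Qp]\,r(n-r)$.
    \begin{enumerate}
        \item Let $\pi$ be an admissible smooth representation of $\GL_n(K)$ over $\FF$ such that some Jordan--H\"older factor of $\pi^{K_1}$ has rank $\geq r$. Then $\dim_{\GL_n(K)}(\pi)\geq d_r$.
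        \item If $p\geq4d_r^3+n$, there is such a $\pi$ with $\dim_{\GL_n(K)}(\pi)=d_r$.
    \end{enumerate}
\end{theorem}

\begin{proof}
    (i) Take $\mu=(1,\ldots,1,0,\ldots,0)$ with $r$ entries equal to $1$, so that $M=\GL_r\times\GL_{n-r}$ and $d=d_r$. Let $\sigma$ be an embedding at which (a) or (b) holds. As a basis of $\fn$ we take the $E_{ij}$ with $i\leq r<j$. As elements of $\Lie M$ we take the $E_{j'j''}$ with $j'>r$ and $j''>n-r$. There are $r(n-r)$ of them. The bracket $[E_{j'j''},E_{ij}]$ is $-E_{ij''}$ if $j=j'$ and is zero otherwise. So the matrix defining $P$ is block diagonal with $n-r$ equal blocks, and $P=\pm\Delta_r^{n-r}$.

    Thus $P^{2dbe}=\pm\Delta_r^c$ for an integer $c\geq1$, and $rc\leq4d^3$ by (\ref{GK Eq degree}). In case (a) we have $c+r-1\leq rc<p$, and Lemma \ref{Pre Lem Cayley} gives $\Delta_r^cL(\lambda_\sigma)\neq0$. In case (b) the same follows from Lemma \ref{Pre Lem deep}, because the weight of $\Delta_r^c$ has all its coefficients on the simple roots $\leq rc$. We conclude by Corollary \ref{GK Cor criterion}.

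    (ii) Put $a\eqdef4d_r^3$ and fix an embedding $\sigma$. Let $\lambda_\sigma\eqdef(a,\ldots,a,0,\ldots,0)$ with $r$ entries equal to $a$, and let $\lambda_\tau\eqdef0$ for $\tau\neq\sigma$. As $a+n-1\leq p$, the Weyl module of $\lambda_\sigma$ is irreducible. So $V\eqdef\bigotimes_\tau L(\lambda_\tau)$ has rank $\geq r$ by (a).

    Let $\overline{P}$ be the lower block triangular parabolic subgroup with Levi factor $M$. Let $\chi$ be a smooth character of $M(K)$ which is $(g_1,g_2)\mapsto\sigma(\det g_1)^a$ on $M(\OK)$, and put $\pi\eqdef\Ind_{\overline{P}(K)}^{\GL_n(K)}\chi$. The projection of $V$ onto its highest weight line is a $\overline{P}(k)$-equivariant map $V\to\chi$. So $V$ embeds into $\pi^{K_1}=\Ind_{\overline{P}(k)}^{\GL_n(k)}\chi$. The dimension of $\pi^{K(p^i)}$ is the number of $\OK/p^i$-points of the Grassmannian $\overline{P}\backslash\GL_n$, which is a constant times $p^{id_r}$. Hence $\dim_{\GL_n(K)}(\pi)=d_r$.
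\end{proof}

\begin{theorem}\label{GK Thm split}
    Let $G$ be a split connected reductive group and $\mu$ a dominant noncentral cocharacter. There is an integer $\delta$, depending only on the root datum of $G$, on $\mu$ and on $[K:\Qp]$, with the following property. Let $\pi$ be an admissible smooth representation of $G(K)$ over $\FF$ such that $\pi^{K_1}$ has a subquotient $\bigotimes_\sigma L(\lambda_\sigma)$ in which some $\lambda_\sigma$ is $\delta$-deep. Then
    \begin{equation*}
        \dim_{G(K)}(\pi)\geq[K:\Qp]\,s(\mu).
    \end{equation*}
\end{theorem}

\begin{proof}
    Over $\overline{\QQ}$, the dual of $\Lie N$ is the weight space of weight $-h$ for $\mu$ in $\Lie G$. The centralizer of a cocharacter has finitely many orbits on each weight space of nonzero weight (\cite{Ric}). So $M$ has an open orbit on the dual of $\Lie N$. Let $\phi$ be a point of this orbit. We can choose $C_1,\ldots,C_s$ in a $\ZZ$-basis of $\Lie M$ such that the linear forms $\phi\circ\ad(C_t)$ on $\Lie N$ are linearly independent. We take for $(x_t)$ a $\ZZ$-basis of $\Lie N$.

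    Then $P$ is the reduction of a polynomial over $\ZZ$ which does not depend on $p$ and does not vanish at $\phi$. Hence $P\neq0$ for all $p$ larger than some constant $p_0$. Take $\delta\eqdef\max(p_0,24d^3)$. The existence of a $\delta$-deep weight implies $p>p_0$. The coefficients of a root on the simple roots are at most $6$, so by (\ref{GK Eq degree}) Lemma \ref{Pre Lem deep} applies to $P^{2dbe}$. We conclude by Corollary \ref{GK Cor criterion}.
\end{proof}

\begin{remark}
    If $\mu$ defines a parabolic subgroup with abelian unipotent radical, then $s(\mu)$ is the dimension of this radical. This gives the values stated in the introduction for $\mathrm{GSp}_{2n}$, $\mathrm{SO}_{2n}$, $E_6$ and $E_7$. For $\mathrm{SO}_{2n+1}$ with $n\geq2$ one takes $\mu=(1,\ldots,1)$, for which $h=2$ and $s(\mu)=n(n-1)/2$.
\end{remark}

\section{Global applications}\label{Sec global}

In this section, we apply the results of \S\ref{Sec GK} to mod $p$ cohomology. We first treat definite unitary groups, and then arbitrary locally symmetric spaces. We assume that $\FF$ is large enough.

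\medskip

We take the global setting of \cite[\S4.2]{LLHL}. Thus $F$ is a CM field in which $p$ is unramified, with maximal totally real subfield $F^+\neq\QQ$, and the places of $F^+$ above $p$ split in $F$. The group $\cG$ is a unitary group in $n\geq2$ variables over $F^+$ as in \textit{loc.\,cit.}, compact at the infinite places and split at the places above $p$. For a compact open subgroup $U$ of $\cG(\mathbb{A}_{F^+}^\infty)$, let $S(U,\FF)$ be the space of functions $\cG(F^+)\backslash\cG(\mathbb{A}_{F^+}^\infty)/U\to\FF$.

We fix a place $v\mid p$ of $F^+$ and put $K\eqdef F_v^+$. We also fix a compact open subgroup $U^v=\prod_{w\neq v}U_w$ away from $v$. Let $\rbar:\Gal(\overline{F}/F)\to\GL_n(\FF)$ be continuous and absolutely irreducible, and let $\fm$ be the corresponding maximal ideal of the Hecke algebra away from a finite set of places containing those above $p$. We consider the admissible smooth representation
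\begin{equation*}
    \pi\eqdef\varinjlim_{U_v}S(U^vU_v,\FF)_\fm
\end{equation*}
of $\GL_n(K)$. It contains the Hecke eigenspace $\pi[\fm]$. For $w\mid p$, let $\rbar_w$ be the restriction of $\rbar$ to a decomposition group at a place above $w$. Recall from \cite[\S2.2]{LLHL} that $\rbar_w$ is \textbf{$\delta$-generic} if the restriction of $\rbar_w^{\mathrm{ss}}$ to inertia has a lowest alcove presentation whose weight is $\delta$-deep in every embedding.

\begin{theorem}\label{Global Thm unitary}
    Put $d\eqdef[K:\Qp]\lfloor n^2/4\rfloor$. Assume that $\rbar_v$ is $(4d^3+6n)$-generic and that $\rbar_w$ is $(6n-2)$-generic for the other places $w\mid p$. Then every nonzero $\GL_n(K)$-subrepresentation $\pi'$ of $\pi$ satisfies $\dim_{\GL_n(K)}(\pi')\geq d$.
\end{theorem}

\begin{proof}
    We use two results on Herzig's set $W^?$ of predicted Serre weights.
    \begin{enumerate}
        \item If $\rbar_w$ is $(6n-2)$-generic for all $w\mid p$ and $\rbar$ is modular of weight $\bigotimes_{w\mid p}V_w$, then $V_w\in W^?(\rbar_w^{\mathrm{ss}})$ for all $w\mid p$ (\cite[Thm.~1.1]{LLHL}, which builds on \cite{Enns}).
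        \item If $\rbar_v$ is $\delta$-generic with $\delta\geq2n$, then every element of $W^?(\rbar_v^{\mathrm{ss}})$ is $(\delta-n)$-deep in every embedding. Indeed, this holds for the Jordan--H\"older factors of the reduction of the corresponding Deligne--Lusztig representation by \cite[Prop.~2.3.7]{LLHLM}. The set $W^?$ is obtained from these factors by the dot action of an element of the extended affine Weyl group, which preserves depth.
    \end{enumerate}

    Let $V_v$ be a Serre weight in the $\GL_n(\OK)$-socle of $\pi'$. Let $\Pi$ be the analogue of $\pi$ with infinite level at all the places above $p$. Then $\mathrm{Hom}_{\GL_n(\OK)}(V_v,\Pi)$ is a nonzero smooth representation of $\prod_{w\mid p,\,w\neq v}\GL_n(\mathcal{O}_{F_w^+})$, so it contains an irreducible one. Hence $\Pi$ contains a Serre weight $\bigotimes_{w\mid p}V_w$ whose factor at $v$ is $V_v$. This means that $\rbar$ is modular of this weight or of its dual, according to the convention. Duality preserves depth, so by (i) and (ii) the weight $V_v$ is $4d^3$-deep in every embedding. It therefore has rank $\geq\lfloor n/2\rfloor$ by (b). As $V_v\subseteq(\pi')^{K_1}$ and $d_{\lfloor n/2\rfloor}=d$, we conclude by Theorem \ref{GK Thm GLn}.
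\end{proof}

Our last result needs no Galois representation. Let now $F$ be any number field, and let $\cG$ be a connected reductive group over $F$ which is isomorphic over $K\eqdef F_v$ to a split group $G$, for some place $v\mid p$. Let $X_U$ be the locally symmetric space of level $U$. We fix $U^v$ such that $U^vK_1$ is neat, and a maximal ideal $\fm$ of the spherical Hecke algebra over $\FF$ away from $p$ and from the ramified places.

\begin{theorem}\label{Global Thm general}
    Let $\mu$ and $\delta$ be as in Theorem \ref{GK Thm split}. Let $i$ be the smallest degree in which $H^i(X_{U^vK_1},\FF)_\fm\neq0$. Assume that the $G(k)$-representation $H^i(X_{U^vK_1},\FF)[\fm]$ has a subquotient $\bigotimes_\sigma L(\lambda_\sigma)$ in which some $\lambda_\sigma$ is $\delta$-deep. Then the Hecke eigenspace
    \begin{equation*}
        \pi\eqdef\varinjlim_{U_v}H^i(X_{U^vU_v},\FF)[\fm]
    \end{equation*}
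    is admissible and satisfies $\dim_{G(K)}(\pi)\geq[K:\Qp]\,s(\mu)$.
\end{theorem}

\begin{proof}
    For $U_v$ open and normal in $K_1$, the cover $X_{U^vU_v}\to X_{U^vK_1}$ is Galois, and its group is a $p$-group. A nonzero representation of a $p$-group over $\FF$ has nonzero invariants. So the Hochschild--Serre spectral sequence, localized at $\fm$, shows by induction that $H^{i'}(X_{U^vU_v},\FF)_\fm=0$ for $i'<i$. It then gives $H^i(X_{U^vU_v},\FF)_\fm^{K_1}=H^i(X_{U^vK_1},\FF)_\fm$. Hence $\pi^{K_1}=H^i(X_{U^vK_1},\FF)[\fm]$. This space is finite-dimensional and $K_1$ is pro-$p$, so $\pi$ is admissible, and Theorem \ref{GK Thm split} applies.
\end{proof}

\end{document}
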